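\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\uk}{\underline{k}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\wG}{\widetilde{G}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\PGL}{PGL}
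\DeclareMathOperator{\Griff}{Griff}

\begin{document}
\title{Non-vanishing of diagonal cycles for a positive proportion of triple products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Gross--Kudla--Schoen diagonal cycles have non-zero $p$-adic Abel--Jacobi image for a positive proportion of triples of newforms. This holds for every prime $p$, both in weight two and growing $p$-power level, and in level one and growing weight. It follows that the cycles defined over $\Q$ generate a subgroup of rank $\gg g^{3}$ in the Griffiths group of $X_{0}(p^{m})^{3}$, where $g$ is the genus. This is the order of growth which the conjectures of Beilinson and Bloch deduce from the signs of the functional equations. For the opposite sign, we show that a positive proportion of central values of triple product $L$-functions are non-zero.

The main step is to determine, up to algebraic dependence, the leading terms of Hecke operators on completed cohomology modulo $p$. They are governed by two explicit polynomials, which come from the Casimir operator.
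\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\f=(f_{1},f_{2},f_{3})$ be a triple of newforms with trivial character and weights $2k_{i}+2$. We assume that $\uk=(k_{1},k_{2},k_{3})$ is \emph{balanced}, meaning that no $k_{i}$ exceeds the sum of the other two. Fix a prime $p$ and an embedding $\overline{\Q}\subset\overline{\Q}_{p}$. Write $V_{\f}$ for the self-dual twist of the tensor product of the three $p$-adic Galois representations, and $L(\f,s)$ for its $L$-function, normalized so that the centre is $s=1/2$. The archimedean root number is $-1$. By Prasad's theorem \cite{Pr}, the places with root number $-1$ are those at which the invariant trilinear form lives on the division algebra. There are therefore two non-vanishing problems, according to the global sign.

Suppose that the sign is $-1$. This is always so in level one, and it is so in level dividing $p^{m}$ as soon as some $f_{i}$ is a principal series at $p$. The conjectures of Beilinson and Bloch then call for a homologically trivial cycle of infinite order. The natural candidate is the diagonal cycle of Gross, Kudla and Schoen \cite{GK}, \cite{GrSc}, and one would like to know that it is often non-trivial. In weight two this is a question about the threefold $X^{3}$, where $X=X_{0}(p^{m})$. If $g$ is the genus of $X$, the signs force the $L$-function of $H^{3}(X^{3})$ to vanish to order $\gg g^{3}$ at the centre. Most of the $V_{\f}$ are irreducible, so following Bloch \cite{Bl} one expects $\gg g^{3}$ cycles over $\Q$ which are independent in
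\begin{equation*}
\Griff(X^{3}):=\frac{\{\text{homologically trivial $1$-cycles on }X_{\overline{\Q}}^{3}\}}{\text{algebraic equivalence}}.
\end{equation*}

Much less has been known. Kerr, Li, Qiu and Yang \cite{KLQY} showed that the modified diagonal has infinite order in the Chow group for an infinite family of modular curves, and Lupoian and Rawson \cite{LR} did so for all $X_{0}(N)$ of large level. Both papers use the Chow--Heegner points of \cite{DRS}. These points involve only the $O(g^{2})$ triples with a repeated entry, and they concern rational equivalence. Shnidman and Sweeting \cite{SS} use semistable reduction to prove that certain Griffiths groups of triple products have positive rank. In higher weight, the formulas of \cite{DR} and \cite{BSV} relate diagonal classes to $p$-adic $L$-functions. However, a triple of Hida families contains only $O(K^{3})$ of the roughly $K^{6}$ triples of level one and weights up to $K$.

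Suppose next that the sign is $+1$. Then $L(\f,1/2)$ is detected by a period on a definite quaternion algebra \cite{HK}, \cite{Ich}. Exact averages of these periods give non-vanishing results for a power of the size of the family; see \cite{FW} and \cite{Gu}. As far as we know, a positive proportion has not been obtained for either sign.

Our approach treats the two signs together. We lift the cycle, or the period, to a single vector $\theta$ in a module built from completed cohomology, and we show that the Hecke translates of $\theta$ span a large space at each finite level. (For linear independence of Hecke translates as a source of non-vanishing, compare \cite{Va}.) Modulo $p$, Hecke operators are matrices over the Iwasawa algebra of a three-dimensional group, whose graded ring is $\F_{p}[\xi_{1},\xi_{2},\xi_{3}]$. We prove in Proposition \ref{P symbols} that the polynomials
\begin{equation}\label{F Q}
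Q_{0}(\xi)=\xi_{2}^{2}+\xi_{1}\xi_{3},\qquad
Q_{1}(\xi)=2\xi_{2}^{p+1}+\xi_{1}\xi_{3}^{p}+\xi_{1}^{p}\xi_{3}
\end{equation}
are algebraic over the eigenvalues of the leading terms of two suitable Hecke operators. The vector $\theta$ lives on the six-dimensional space $\xi^{(1)}+\xi^{(2)}+\xi^{(3)}=0$, where the six functions $Q_{j}(\xi^{(i)})$ are algebraically independent. As a result, one non-zero specialization of $\theta$ forces a positive proportion of them to be non-zero. Two earlier ideas are essential here. The Casimir operator is expressed through Sen weights, as in Dospinescu--Pa\v{s}k\={u}nas--Schraen \cite{DPS}. Its symbols at special radii carry information modulo $p$, as discovered by Sorgdrager \cite{So}.

Write $\mathcal{F}(N)$ for the set of newforms of weight two, trivial character and level dividing $N$. The following statements are contained in Theorem \ref{T Main}. They hold for every prime $p$ and for all large $m$ and $K$.

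\begin{itemize}
\item[$(A)$] For a positive proportion of the $\f\in\mathcal{F}(p^{m})^{3}$, some twisted diagonal cycle on $X_{0}(p^{m})^{3}$ has a $p$-adic Abel--Jacobi image with non-zero $\f$-component. The cycles defined over $\Q$ generate a subgroup of rank $\gg g^{3}$ in $\Griff(X_{0}(p^{m})^{3})$.

\item[$(B)$] For a positive proportion of the balanced triples of cuspidal eigenforms of level one and weights at most $K$, the diagonal class in $H^{1}(\Q,V_{\f})$ is non-zero. In particular, so is the Bloch--Kato Selmer group of $V_{\f}$.

\item[$(C)$] Let $D$ be a product of an odd number of distinct primes. Then $L(\f,1/2)\neq0$ for a positive proportion of the triples of newforms of level $D$ and weights at most $K$. If $p\nmid D$, the same is true in $\mathcal{F}(Dp^{m})^{3}$.
\end{itemize}

The proportions depend on $p$ and $D$, and we do not compute them. One expects non-vanishing for almost all triples of the appropriate sign; our method does not give this.

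\section{Modular forms and completed Hecke modules}

Let $\wG:=\PGL_{2}(\Z_{p})$, let $G_{n}$ be its principal congruence subgroup of level $p^{n}$, and set $G:=G_{3}$. Then $G$ is a uniform pro-$p$ group of dimension three, and $G_{n}=G^{p^{n-3}}$ for $n\geq3$. We write $\Lambda:=\Z_{p}[[G]]$ and $\Omega:=\Lambda/p$, and $I$ for the maximal ideal of $\Omega$. On modules and their elements, a bar denotes reduction modulo $p$; on varieties it denotes base change to $\overline{\Q}$.

Let $W_{k}:=\mathrm{Sym}^{2k}(\Q_{p}^{2})\otimes\det^{-k}$. Let $\cP_{K}$ be the space of functions on $\wG$ spanned by the matrix coefficients of $W_{0},\dots,W_{K}$, so that $\cP_{K}\cP_{K'}\subset\cP_{K+K'}$. Write $\mathrm{Ad}(\gamma)\in\mathrm{GL}_{4}(\Z_{p})$ for the matrix of conjugation by $\gamma\in\wG$ on $\mathbf{M}_{2}(\Z_{p})$. The entries of $\mathrm{Ad}(\gamma)^{\pm1}$ belong to $\cP_{1}$, and $\mathrm{Ad}(\gamma)\equiv1\bmod p^{n}$ if and only if $\gamma\in G_{n}$.

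\subsection{Hecke modules}

Let $M$ be a compact right $\Z_{p}[[\wG]]$-module. Let $\T$ be a finite product of commutative complete Noetherian local $\Z_{p}$-algebras with finite residue fields. Suppose that $\T$ acts continuously and faithfully on $M$ and commutes with $\wG$. We write $\rr$ for the Jacobson radical of $\T$.

\begin{definition}
We call $(M,\T)$ a \emph{Hecke module} if the following hold.
\begin{itemize}
\item[(H1)] There is an exact sequence of $\Lambda$-modules $0\to M\to P\to P'\to C\to0$, in which $P$ and $P'$ are finite free over $\Lambda$ and $C$ is finite free over $\Z_{p}$.
\item[(H2)] $\T$ acts semisimply on $M\otimes_{\Lambda}W$ when $W=W_{k}$ or $W=\Q_{p}[G/G_{n}]$.
\item[(H3)] There is a rigid analytic function $S$ on the generic fibre of $\mathrm{Spf}\,\T$ which, for every $k$, takes the value $k(k+1)$ at each eigensystem occurring in $M\otimes_{\Lambda}W_{k}$.
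\end{itemize}
\end{definition}

Since $\overline{M}/\overline{M}I$ is finite, there is an integer $e_{0}\geq1$ such that
\begin{equation}\label{F nilpotent}
\rr^{e_{0}}\overline{M}\subset\overline{M}I.
\end{equation}

\begin{example}\label{E curves}
For $n\geq3$, let $Y_{n}/\Q$ be the open modular curve for $\PGL_{2}$ of level $G_{n}\prod_{\ell\neq p}\PGL_{2}(\Z_{\ell})$, and set $Y:=Y_{3}$. As $G$ is torsion free, $Y_{n}\to Y$ is an \'{e}tale $G/G_{n}$-torsor. Put
\begin{equation*}
M:=\varprojlim\nolimits_{n}H^{1}(\overline{Y}_{n},\Z_{p}),
\end{equation*}
the limit being taken along trace maps. Let $\T$ be the closed subalgebra of $\mathrm{End}_{\Lambda}(M)$ generated by the $T_{\ell}$ with $\ell\neq p$.

The space $Y(\mathbb{C})$ is homotopy equivalent to a finite graph. The tower therefore has a chain complex $C_{1}\to C_{0}$ of finite free $\Lambda$-modules, and $M=\mathrm{coker}(C_{0}^{\ast}\to C_{1}^{\ast})$. In particular $M\otimes_{\Lambda}W=H^{1}(\overline{Y},W)$, and (H2) follows from the Eichler--Shimura isomorphism. The number of components of $\overline{Y}_{n}$ is at most $[\Z_{p}^{\times}:\Z_{p}^{\times2}]$, so the cokernel of $C_{1}\to C_{0}$ is finite free over $\Z_{p}$. Extend this map to a free resolution $0\to C_{3}\to\dots\to C_{0}$. By Poincar\'{e} duality for $G$, the dual complex has cohomology only in degree three, where it is finite free over $\Z_{p}$. This gives (H1), with $P=C_{2}^{\ast}$ and $P'=C_{3}^{\ast}$.

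The compact ring $\T$ has finitely many maximal ideals, because $\overline{M}/\overline{M}I$ is finite, and it embeds in the product of its weight two specializations. By Chebotarev's theorem it carries a continuous two-dimensional determinant of $\mathrm{Gal}(\overline{\Q}/\Q)$, unramified outside $p$, with Frobenius traces $T_{\ell}$. Hence $\T$ is Noetherian \cite[\S3]{Ch}. For a continuous determinant of $\mathrm{Gal}(\overline{\Q}_{p}/\Q_{p})$ over a rigid space, the coefficients of the Sen polynomials of its specializations are the values of rigid functions \cite[Theorem 1.1]{PQ}. At an eigensystem of weight $2k+2$ the Sen polynomial has discriminant $(2k+1)^{2}$. This gives (H3).
\end{example}

\begin{example}\label{E definite}
Let $B$ be the definite quaternion algebra of discriminant $D$, with $p\nmid D$, and let $\mathcal{O}_{B}$ be a maximal order. Set
\begin{equation*}
\mathcal{X}:=B^{\times}\backslash(B\otimes\mathbb{A}_{f})^{\times}/\mathbb{A}_{f}^{\times}\prod\nolimits_{\ell\neq p}\mathcal{O}_{B,\ell}^{\times},\qquad M:=\Z_{p}[[\mathcal{X}]].
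\end{equation*}
The group $G$ acts freely on $\mathcal{X}$ with finitely many orbits, so (H1) holds with $P=M$. Let $\T$ be topologically generated by the $T_{\ell}$ with $\ell\nmid Dp$. The other conditions follow as in Example \ref{E curves}, by the Jacquet--Langlands correspondence.
\end{example}

We will use the standard fact that a newform with trivial character, whose component at $p$ has a non-zero $G_{n}$-fixed vector, has level not divisible by $p^{2n+1}$. Indeed, an eigenvector for the diagonal torus gives, after conjugation, a vector of level $p^{2n}$ in a twist by a character modulo $p^{n}$, and twisting back preserves this level.

\subsection{Trilinear coinvariants and their specializations}

For a finitely generated $\Lambda$-module $A$ and $n\geq3$, define
\begin{equation*}
\N(A):=(A\widehat{\otimes}A\widehat{\otimes}A)_{G},\qquad \N_{n}(A):=\N(A_{G_{n}}),
\end{equation*}
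where subscripts denote coinvariants and $G$ acts diagonally. Thus $\N(A)=\varprojlim\N_{n}(A)$. The module $\N(P)$ is a sum of copies of $\Z_{p}[[G^{3}/G]]$. We identify $G^{3}/G$ with $G^{2}$ by $(\gamma_{i})\mapsto(\gamma_{1}\gamma_{3}^{-1},\gamma_{2}\gamma_{3}^{-1})$, so that $\N_{n}(P)$ is a sum of copies of $\Z_{p}[(G/G_{n})^{2}]$.

For a Hecke module, $\N(M)$ has commuting actions of $\T^{\otimes3}$ and $\wG/G$. We write $\Nm$ for the sum of the elements of $\wG/G$.

\begin{lemma}\label{L injective}
The map $\N(M)/p\to\N(P)/p$ is injective.
\end{lemma}

\begin{proof}
Let $A$ be a compact $\Omega$-module. The sequence (H1) splits over $\Z_{p}$, so it stays exact after applying $\widehat{\otimes}A$. For the diagonal action, $P\widehat{\otimes}A$ and $P'\widehat{\otimes}A$ are induced, hence have no higher homology. Therefore
\begin{equation*}
\ker\big((M\widehat{\otimes}A)_{G}\to(P\widehat{\otimes}A)_{G}\big)=H_{2}(G,C\otimes A),\qquad H_{2}(G,M\widehat{\otimes}A)=H_{4}(G,C\otimes A)=0.
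\end{equation*}
Now replace the three factors $M$ by $P$, one at a time. At each step the kernel is $H_{2}$ of a module having $M$ or $P$ as a tensor factor, so it vanishes.
\end{proof}

By the Clebsch--Gordan rule, $W_{\uk}:=W_{k_{1}}\otimes W_{k_{2}}\otimes W_{k_{3}}$ has a non-zero invariant vector $\Delta_{\uk}$ exactly when $\uk$ is balanced, and then it is unique up to a scalar. Define
\begin{equation*}
\spe_{\uk}:\N(M)\to\bigotimes\nolimits_{i=1}^{3}\big(M\otimes_{\Z_{p}[[\wG]]}W_{k_{i}}\big),\qquad y\mapsto y\otimes\Delta_{\uk}.
\end{equation*}
The technique of integrating $\Delta_{\uk}$ against a product of distributions, so as to treat all $\uk$ at once, is used in \cite{GS} for periods and in \cite{BSV} for cycles. Here we use measures on the whole group, and so we need no restriction on slopes.

\begin{lemma}\label{L weights}
Let $y\in\N(M)$, $e\geq0$ and $K\geq32p^{n+e}$. Suppose that $\spe_{\uk}(y)=0$ for all balanced $\uk$ with $k_{i}\leq K$. Then the image of $\Nm y$ in $\N_{n}(P)$ is divisible by $p^{e+1}$.
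\end{lemma}

\begin{proof}
Each coordinate $M\to\Lambda$ of the map $M\to P$ is the composite of a $\wG$-linear map $M\to\Z_{p}[[\wG]]$ with restriction of measures to $G$. Choose three coordinates, and let $\mu$ be the measure on $\wG^{3}$ which they attach to a lift of $y$ to $M^{\widehat{\otimes}3}$. By hypothesis $\mu$ kills the coordinates of $\gamma\mapsto\gamma\Delta_{\uk}$ for $k_{i}\leq K$. These span the functions in $\cP_{K}^{\otimes3}$ which are right invariant under the diagonal $\wG$.

The coordinates of $\Nm y$ in $\N_{n}(P)$ are the integrals
\begin{equation*}
\int_{\wG^{3}}1_{c_{1}}(\gamma_{1}\gamma_{3}^{-1})\,1_{c_{2}}(\gamma_{2}\gamma_{3}^{-1})\,d\mu,\qquad c_{1},c_{2}\in G/G_{n}.
\end{equation*}
The functions $\binom{x}{i}$ with $i<p^{n}$ span the $\F_{p}$-valued functions on $\Z/p^{n}$. Hence $1_{c_{i}}$ is congruent modulo $p$ to a $\Z_{p}$-valued polynomial of degree less than $16p^{n}$ in the entries of $\mathrm{Ad}$. The $p^{e}$-th power of this polynomial is congruent to $1_{c_{i}}$ modulo $p^{e+1}$. So the integrand is congruent modulo $p^{e+1}$ to a function killed by $\mu$.
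\end{proof}

\section{Diagonal classes, periods and their $p$-adic lifts}

\subsection{\label{SS cycles}Diagonal cycles}

We use continuous \'{e}tale cohomology \cite{Ja}. If $U/\Q$ is a smooth affine threefold, then $H^{4}(\overline{U},\Z_{p})=0$. The Hochschild--Serre spectral sequence therefore attaches to every $1$-cycle $Z$ on $U$ a class
\begin{equation*}
\AJ(Z)\in H^{1}\big(\Q,H^{3}(\overline{U},\Z_{p}(2))\big).
\end{equation*}
The same construction applies to homologically trivial cycles on smooth projective varieties. It commutes with correspondences between projective varieties, with finite push-forward and with flat pull-back.

Let $X=X_{0}(p^{m})$, and let $\iota_{i}:X^{3}\to X^{3}$ replace the $i$-th coordinate by the cusp $\infty$. The idempotent $\varepsilon:=\prod_{i}(1-\iota_{i\ast})$ of \cite{GrSc} kills each K\"{u}nneth component having a factor $H^{2}(\overline{X})$. Hence $\varepsilon Z$ is homologically trivial for every $1$-cycle $Z$, and
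\begin{equation*}
\AJ(\varepsilon Z)\in H^{1}\big(\Q,H^{1}(\overline{X},\Q_{p})^{\otimes3}(2)\big).
\end{equation*}
The cycles $Z$ and $\varepsilon Z$ agree on $Y_{0}(p^{m})^{3}$. Moreover, $H^{1}(\overline{X},\Q_{p})$ is the cuspidal summand of the cohomology of $Y_{0}(p^{m})$. So for a triple $\f$ of cusp forms, the $\f$-component of $\AJ(\varepsilon Z)$ is that of the class of $Z|_{Y_{0}(p^{m})^{3}}$. Here and below, eigencomponents are taken over $\overline{\Q}_{p}$.

An element $\gamma\in\PGL_{2}(\Q_{p})$ defines a finite correspondence over $\Q$ from $Y_{n}$ to $Y_{0}(p^{m})$. A \emph{twisted diagonal cycle} on $X^{3}$ is the closure of the image of the diagonal of some $Y_{n}^{3}$ under a triple of such correspondences.

We will need one non-zero class. As in \cite{KLQY} and \cite{LR}, we obtain it from a Chow--Heegner point. For our purpose a short gonality argument is enough.

\begin{lemma}\label{L seed}
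If $m$ is large and $\Delta$ is the diagonal of $X_{0}(p^{m})^{3}$, then $\AJ(\varepsilon\Delta)\neq0$.
\end{lemma}

\begin{proof}
Fix a prime $r\equiv-1\bmod8p$ and an odd prime $\ell\neq p$. Let $E$ be the divisor of fixed points of the correspondence $T_{r}$ on $X$, and let $d$ be its degree. The divisor $E$ is effective. It contains a non-cuspidal point: since $-r$ is a square in $\Z_{p}^{\times}$, an elliptic curve with multiplication by $\Z[\sqrt{-r}]$ has a cyclic subgroup of order $p^{m}$ stable under $\sqrt{-r}$. By the Lefschetz formula and the bound for traces in \cite[Proposition 4]{Se},
\begin{equation*}
d=2(r+1)-2\,\mathrm{tr}\big(T_{r}\mid S_{2}(\Gamma_{0}(p^{m}))\big)=O(mp^{m/2}).
\end{equation*}
Using $T_{r}\infty=(r+1)\infty$, one finds that $\mathrm{pr}_{3\ast}(\varepsilon\Delta\cdot\mathrm{pr}_{12}^{\ast}T_{r})=E-d\infty$.

Suppose that $\AJ(\varepsilon\Delta)=0$. Then $E-d\infty$ has trivial Kummer class with $\Q_{p}$-coefficients. By the Mordell--Weil theorem it is a torsion point of $J_{0}(p^{m})(\Q)$. Rational torsion injects into $J_{0}(p^{m})(\F_{\ell})$, on which $T_{\ell}=\ell+1$ by the Eichler--Shimura relation. Thus $T_{\ell}E$ is linearly equivalent to $(\ell+1)E$. These two divisors are different, because a non-cuspidal point has an infinite $T_{\ell}$-orbit. So the gonality of $X$ is at most $(\ell+1)d$. But it is at least $7p^{m}/800$ by \cite{Ab}, a contradiction for large $m$.
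\end{proof}

\subsection{The lift of the diagonal class}

Let $M$ be as in Example \ref{E curves}. The smooth affine threefold $U_{n}:=Y_{n}^{3}/G$ is finite \'{e}tale over $Y^{3}$. Cohomology in the top degree is right exact in the coefficients, so $H^{3}(\overline{U}_{n},\Z_{p})=\N_{n}(M)$. The diagonal curve $Y=Y_{n}/G\subset U_{n}$ gives a class
\begin{equation*}
\kappa_{n}\in H^{1}\big(\Q,\N_{n}(M)(2)\big).
\end{equation*}
It is $\wG$-invariant, and its pull-back to $Y_{n}^{3}$ is the class of the diagonal. The map $U_{n+1}\to U_{n}$ sends $Y$ isomorphically to $Y$. So the $\kappa_{n}$ are compatible, and they come from a class $\kappa\in H^{1}(\Q,\N(M)(2))$.

Equivalently, $\kappa_{n}$ is the image of the base point section of the sheaf $\Z_{p}[(G/G_{n})^{3}/G]$ under the Gysin map of $Y\to Y^{3}$. By functoriality in the sheaf, $\spe_{\uk}(\kappa)$ is the projection to level one of the Gysin image of $\Delta_{\uk}\in H^{0}(Y,W_{\uk})$. Its component at a triple $\f$ of cusp forms of level one is the \emph{diagonal class}
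\begin{equation*}
\kappa(\f)\in H^{1}(\Q,V_{\f}).
\end{equation*}
Up to a non-zero scalar this is the class of \cite[\S3]{BSV}, and it belongs to the Bloch--Kato Selmer group.

We now replace $\kappa$ by a vector. We fix a basis of $\Z_{p}(2)$ and drop the twist from the notation.

\begin{proposition}\label{P theta}
There is $\theta\in\N(M)$ with $\Nm\theta\neq0$ and with the following property. If an eigencomponent of $\kappa_{n}$, or of $\spe_{\uk}(\kappa)$, vanishes, then so does the corresponding eigencomponent of the image of $\theta$.
\end{proposition}

\begin{proof}
Let $\phi$ be a geometric Frobenius element at a prime $\ell\neq p$. On $M$ we have $\phi^{2}-T_{\ell}\phi+\ell=0$. Let $\alpha_{i}$ run over the two formal roots of this equation for the $i$-th factor, and put
\begin{equation*}
H(x)=\sum\nolimits_{j}H_{j}x^{j}:=\prod(x-\ell^{-2}\alpha_{1}\alpha_{2}\alpha_{3})\in\T^{\otimes3}[x].
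\end{equation*}
Then $H(\phi)=0$ on $\N(M)(2)$. Choose a cocycle $c$ representing $\kappa$, and define
\begin{equation*}
\theta(\tau):=H(1)c(\tau)+(\tau-1)\sum\nolimits_{j}H_{j}c(\phi^{j}),\qquad\tau\in\mathrm{Gal}(\overline{\Q}/\Q).
\end{equation*}
This cocycle represents $H(1)\kappa$. Suppose that $c(\tau)=(\tau-1)y$ in some eigencomponent. Then $\sum_{j}H_{j}c(\phi^{j})=-H(1)y$ there, so $\theta(\tau)$ vanishes there for every $\tau$.

The diagonal of $Y_{n}^{3}$ pushes forward to a positive multiple of the diagonal of $Y_{0}(p^{n})^{3}$. By Lemma \ref{L seed}, some $\kappa_{n}$ therefore has a non-zero component at a triple $\f$ of cusp forms. At $\f$ the roots of $H$ have complex absolute value $\ell^{-1/2}$, so $H(1)\neq0$ there. Hence $\Nm(H(1)\kappa_{n})=[\wG:G]H(1)\kappa_{n}\neq0$. We may thus take $\theta:=\theta(\tau)$ for a suitable $\tau$.
\end{proof}

\subsection{\label{SS period}The lift of the trilinear period}

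Let $M$ be as in Example \ref{E definite}. Then $\N(M)=\Z_{p}[[\mathcal{X}^{3}/G]]$, and we put
\begin{equation*}
\theta:=\sum\nolimits_{x\in\mathcal{X}/G}[(x,x,x)],\qquad\text{so that }\Nm\theta=[\wG:G]\,\theta\neq0.
\end{equation*}
The dual of $\N_{n}(M)[1/p]$ consists of the $G$-invariant functions on $(\mathcal{X}/G_{n})^{3}$, and pairing with $\theta$ is summation over the diagonal. The dual of $M\otimes_{\Z_{p}[[\wG]]}W_{k}$ is the space of $W_{k}^{\vee}$-valued modular forms of maximal level on $B^{\times}$, and
\begin{equation*}
\langle\varphi_{1}\otimes\varphi_{2}\otimes\varphi_{3},\spe_{\uk}(\theta)\rangle=\sum\nolimits_{x\in\mathcal{X}/G}\langle\varphi_{1}(x)\otimes\varphi_{2}(x)\otimes\varphi_{3}(x),\Delta_{\uk}\rangle.
\end{equation*}
Up to a non-zero constant, these sums are the global trilinear periods; see \cite{GS} for the comparison. By \cite{HK} and \cite{Ich}, if the trilinear period is non-zero on the Jacquet--Langlands transfer of $\f$, then $L(\f,1/2)\neq0$. So $L(\f,1/2)\neq0$ whenever $\theta$ has a non-zero eigencomponent at a triple $\f$ of cusp forms.

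\section{Distribution algebras and slopes}

\subsection{Valuations and the Casimir operator}

The Lie lattice of $G$ has the basis
\begin{equation*}
x_{1}=p^{3}\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad x_{2}=p^{3}\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad x_{3}=p^{3}\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\end{equation*}
Put $u_{i}:=[\exp x_{i}]-1\in\Lambda$. Every element of $\Lambda$ is uniquely an ordered power series in the $u_{i}$. For an integer $s\geq2$, set
\begin{equation*}
v_{s}\Big(\sum\lambda_{\alpha}u^{\alpha}\Big):=\min\nolimits_{\alpha}\big(s\,\mathrm{ord}_{p}\lambda_{\alpha}+|\alpha|\big),\qquad\|\cdot\|_{s}:=p^{-v_{s}/s},
\end{equation*}
and let $\mathcal{D}_{s}$ be the completion of $\Lambda[1/p]$. We recall the following facts from \cite[\S4]{ST}. The function $v_{s}$ is a valuation, with commutative graded ring $\gr\mathcal{D}_{s}=\F_{p}[\pi^{\pm1},\xi_{1},\xi_{2},\xi_{3}]$, where $\pi$ and $\xi_{i}$ are the symbols of $p$ and $u_{i}$. The Banach algebra $\mathcal{D}_{s}$ is Noetherian and flat over $\Lambda$. The limit $\mathcal{D}:=\varprojlim\mathcal{D}_{s}$ is the Fr\'{e}chet algebra of locally analytic distributions on $G$.

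Likewise, the $I$-adic order $v$ is a valuation on $\Omega$, with $\gr\Omega=\F_{p}[\xi]$. We write $\sigma_{s}$ and $\sigma$ for the symbol maps. We write $\cQ_{s}$ and $\cQ$ for the completed skew fields of fractions of $(\Lambda,v_{s})$ and $(\Omega,v)$.

The localization $\Lambda_{(p)}$ at the prime ideal $p\Lambda$ is a non-commutative discrete valuation ring with uniformizer $p$. For a fixed $\lambda\in\Lambda_{(p)}$, writing $\lambda$ as a fraction shows that
\begin{equation}\label{F limit}
\begin{array}{ll}
v_{s}(\lambda)=v(\overline{\lambda})\text{ and }\sigma_{s}(\lambda)=\sigma(\overline{\lambda})\text{ for all large }s&\text{if }\overline{\lambda}\neq0,\\
v_{s}(\lambda)\to\infty\text{ as }s\to\infty&\text{if }\overline{\lambda}=0.
\end{array}
\end{equation}

\begin{lemma}\label{L Schwarz}
For every $s$ there are $s'\geq s$ and $c,\delta>0$ such that $\|\mu\|_{s}\leq c\,p^{-\delta K}\|\mu\|_{s'}$ whenever $\mu\in\mathcal{D}$ kills $\cP_{K}$.
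\end{lemma}

\begin{proof}
Write $\gamma\in G$ as $\prod_{i}\exp(t_{i}x_{i})$. Suitable linear combinations $\eta_{1},\eta_{2},\eta_{3}$ of the entries of $p^{-3}(\mathrm{Ad}(\gamma)-1)$ satisfy $\eta_{i}\equiv t_{i}\bmod p\Z_{p}\langle t\rangle$. They belong to $\cP_{1}$ and define an isomorphism of $p$-adic manifolds $G\simeq\Z_{p}^{3}$. By Amice's theorem, the topology of $\mathcal{D}$ is also defined by the increasing family of norms
\begin{equation*}
\|\mu\|_{s}':=\sup\nolimits_{\alpha}\Big|\int\binom{\eta}{\alpha}d\mu\Big|\,p^{-|\alpha|/s}.
\end{equation*}
If $\mu$ kills $\cP_{K}$, only the terms with $|\alpha|>K$ contribute. Hence $\|\mu\|_{s}'\leq p^{-K/2s}\|\mu\|_{2s}'$ for every $s$, and the claim follows by comparing the two families of norms.
\end{proof}

The Casimir operator $z:=x_{2}^{2}+x_{1}x_{3}-p^{3}x_{2}$ is central in $\mathcal{D}$ and acts on $W_{k}$ by $p^{6}k(k+1)$. Call $s$ \emph{critical} if $s=(p-1)q$ with $q=p^{j}$ and $j\geq1$. The next computation is of the kind introduced in \cite{So}.

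\begin{lemma}\label{L Casimir}
For critical $s$ we have $v_{s}(z)=2(q-js)$ and, with the notation of \eqref{F Q},
\begin{equation*}
\sigma_{s}(z)=\pi^{-2j-2}\big(Q_{0}^{q}\pi^{2}+Q_{1}^{q}\pi+Q_{0}^{pq}\big).
\end{equation*}
\end{lemma}

\begin{proof}
In the series $x_{i}=\log(1+u_{i})$, the terms of least valuation are those of degrees $q$ and $pq$. So $v_{s}(x_{i})=q-js$ and $\sigma_{s}(x_{i})=\pi^{-j-1}(\pi\xi_{i}^{q}+\xi_{i}^{pq})$. The term $p^{3}x_{2}$ has valuation larger than $2(q-js)$. Therefore $\sigma_{s}(z)$ is the value of $Q_{0}$ at the $\sigma_{s}(x_{i})$.
\end{proof}

\begin{lemma}\label{L independent}
The polynomials $Q_{0}$ and $Q_{1}$ are coprime. The six functions $Q_{j}(\xi^{(i)})$ are algebraically independent on the space $\xi^{(1)}+\xi^{(2)}+\xi^{(3)}=0$.
\end{lemma}

\begin{proof}
The form $Q_{0}$ is irreducible and vanishes at $(x^{2},xy,-y^{2})$, where $Q_{1}=-(xy^{p}-x^{p}y)^{2}$. This proves the first claim.

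Let $p$ be odd, and let $\langle\,,\rangle$ be the polar form of $Q_{0}$, which is non-degenerate. Write $\xi^{[p]}=(\xi_{i}^{p})$. Then $dQ_{0}=\langle\xi,\cdot\rangle$ and $dQ_{1}=\langle\xi^{[p]},\cdot\rangle$. Choose $\omega_{1},\omega_{2},\omega_{3}\in\overline{\F}_{p}$ linearly independent over $\F_{p}$, and consider the point
\begin{equation*}
\xi^{(1)}=(\omega_{1},-\omega_{2},0),\qquad\xi^{(2)}=(0,\omega_{2},-\omega_{3}),\qquad\xi^{(3)}=(-\omega_{1},0,\omega_{3}).
\end{equation*}
The pairs $\xi^{(i)},\xi^{(i)[p]}$ span the three coordinate planes, whose orthogonal lines are independent. A tangent vector killed by the six differentials consists of three vectors on these lines with sum zero, so it vanishes. The Jacobian criterion applies.

Let $p=2$, and write $\xi^{(1)}=(e,h,f)$ and $\xi^{(2)}=(e',h',f')$. The three values of $Q_{1}$ depend only on $(e,f,e',f')$. Their differentials are independent, with common kernel spanned by $(e^{2},f^{2},e'^{2},f'^{2})$. The sum of the three values of $Q_{0}$ is $ef'+e'f$, whose differential does not kill this vector. So these four functions are independent. The functions $h^{2}+ef$ and $h'^{2}+e'f'$ then involve two new variables.
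\end{proof}

\subsection{Slope decompositions over skew fields}

Let $\mathcal{E}$ be $\cQ$ or $\cQ_{s}$. In this subsection $v$ denotes its valuation and $\varpi$ a uniformizer. Let $V$ be a right $\mathcal{E}$-vector space of dimension $h$. Given a basis, we define $v$ on vectors and on endomorphisms as the least valuation of an entry. A change of basis alters $v$ by a bounded amount.

An endomorphism $a$ has \emph{slope} $\rho\in\Q$ if it is invertible and $v(a^{n})=n\rho+O(1)$ for $n\in\Z$. It has slope $\infty$ if it is nilpotent.

\begin{lemma}\label{L slopes}
Let a commutative ring $T$ act on $V$.
\begin{itemize}
\item[$(1)$] There is a $T$-stable decomposition $V=\bigoplus V_{i}$ such that each $a\in T$ has a slope $w_{i}(a)\in\frac{1}{h!}\Z\cup\{\infty\}$ on $V_{i}$. The $w_{i}$ are distinct valuations on $T$, possibly taking the value $\infty$ on a non-zero prime ideal.
\item[$(2)$] Given finitely many $a\in T$ with $w_{i}(a)\in\Z$, there is a basis of $V_{i}$ in which $v(a)=w_{i}(a)$ for all of them.
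\item[$(3)$] Suppose that $v(a)\geq\rho\in\Z$ in a basis of $V_{i}$. Then the component of $a$ of degree $\rho$, a matrix over $\gr\mathcal{E}$, is invertible if $w_{i}(a)=\rho$ and nilpotent otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
For $(1)$ we may suppose that $V$ is indecomposable, and afterwards collect the summands with equal valuations. Let $a\in T$ be non-nilpotent on $V$. A cyclic subspace has a basis $x,ax,\dots,a^{k-1}x$ and a relation $a^{k}x=\sum_{i<k}a^{i}x\lambda_{i}$. If some $\lambda_{i}\neq0$, put $\rho_{x}:=\min v(\lambda_{i})/(k-i)$ and give $\sum a^{i}x\mu_{i}$ the valuation $\min(i\rho_{x}+v(\mu_{i}))$. Then $a$ raises valuations by at least $\rho_{x}$. On the graded module it acts by a companion matrix over the commutative ring $\gr\mathcal{E}$, and this matrix is not nilpotent. Since $V$ is a finite sum of cyclic subspaces, we get $v(a^{n})=n\rho+O(1)$ for $n\geq0$, for some $\rho\in\frac{1}{h!}\Z$.

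The semilinear map $\psi(x):=a^{h!}x\varpi^{-h!\rho}$ has bounded powers, so it preserves a lattice $\cL$. Fitting's lemma for the quotients $\cL/\cL\varpi^{k}$ gives $\cL=\cL'\oplus\cL''$, with $\psi$ bijective on $\cL'\neq0$ and topologically nilpotent on $\cL''$. The span of $\cL'$ consists of the vectors having a bounded backward $\psi$-orbit. The span of $\cL''$ consists of those whose forward orbit tends to zero. Both are $T$-stable, so $\cL''=0$ and $a$ has slope $\rho$. Slopes of commuting operators add under products, and the binomial theorem gives the ultrametric inequality.

For $(2)$, the maps $x\mapsto ax\varpi^{-w_{i}(a)}$ generate a bounded abelian group. Take a basis of a lattice stable under this group.

For $(3)$, let $\cL$ be the lattice spanned by the basis. If the component is not nilpotent, then $v(a^{n})=n\rho$ for all $n\geq0$, so $w_{i}(a)=\rho$. If it is not invertible, then $a^{n}\cL$ has colength at least $n$ in $\cL\varpi^{n\rho}$, which excludes $w_{i}(a)=\rho$.
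\end{proof}

\begin{lemma}\label{L Hensel}
Let $t$ be a block matrix over $\mathcal{E}$. Suppose that its diagonal blocks $t_{i}$ have invertible symbols and distinct valuations, all at most $\rho$, and that the other blocks have valuation at least $c>\rho$. Then there is a matrix $\gamma$ with $v(\gamma-1)\geq c-\rho$ such that $\gamma^{-1}a\gamma$ is block diagonal for every $a$ commuting with $t$.
\end{lemma}

\begin{proof}
For $i\neq j$, the map $y\mapsto t_{i}y-yt_{j}$ is bijective and raises valuations by exactly $\min(v(t_{i}),v(t_{j}))$, since one of its two terms dominates. Write $t=t^{0}+\eta$, with $t^{0}$ the block diagonal part. We can solve $t^{0}y-yt^{0}=-\eta$ with $v(y)\geq c-\rho$. Then
\begin{equation*}
(1+y)^{-1}t(1+y)=t^{0}+(1+y)^{-1}\eta y,
\end{equation*}
and the last term has valuation greater than $c$. Iterating, we conjugate $t$ to a block diagonal matrix whose blocks have the same symbols as the $t_{i}$. By the first sentence, a matrix commuting with it is block diagonal.
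\end{proof}

\section{The symbols of the Hecke operators}

Throughout this section $(M,\T)$ is a Hecke module.

\subsection{The size of the special fibre}

The ring of rigid functions on the generic fibre of $\mathrm{Spf}\,\T$ is $\varprojlim_{\nu}\T[\rr^{\nu}/p]^{\wedge}[1/p]$, the completion being $p$-adic. By (H3) we can therefore choose $S_{i}\in\T[1/p]$ converging to $p^{6}S$, with
\begin{equation}\label{F Cauchy}
S_{i'}-S_{i}\in p^{i}\,\T[\rr^{i}/p]\qquad\text{for }i'\geq i.
\end{equation}
The following lemma is a form of the interpolation argument of \cite{DPS}.

\begin{lemma}\label{L Sen}
For every $x\in M$ and every $s$, we have $S_{i}x\to xz$ in $M\otimes_{\Lambda}\mathcal{D}_{s}$.
\end{lemma}

\begin{proof}
Give $M\otimes_{\Lambda}\mathcal{D}_{s}$ the quotient norm defined by a finite set of generators of $M$. Then $\T$ acts with norm at most one. By \eqref{F nilpotent}, so does $\rr^{e_{0}s}/p$. Hence $S_{i}x$ converges, by \eqref{F Cauchy}. As $s$ varies, we obtain an element $\mu:=\lim S_{i}x-xz$ of $P\otimes_{\Lambda}\mathcal{D}$. By (H2) and (H3), $S_{i}$ tends to $p^{6}k(k+1)$ on $M\otimes_{\Lambda}W_{k}$. So the coordinates of $\mu$ kill every $\cP_{K}$, and $\mu=0$ by Lemma \ref{L Schwarz}. Finally, $M\otimes\mathcal{D}_{s}\to P\otimes\mathcal{D}_{s}$ is injective by flatness.
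\end{proof}

Bounds like the next one are known under genericity hypotheses (see \cite{BHHMS}), and for a single Banach representation with infinitesimal character \cite{So}. We need the whole special fibre, with no hypothesis on $p$ or on the residual representations. We therefore combine the method of \cite{So} with the Artin--Rees lemma.

\begin{proposition}\label{P fibre}
We have $\dim_{\F_{p}}\overline{M}/(\rr\overline{M}+\overline{M}I^{k})=O(k)$.
\end{proposition}

\begin{proof}
The module $\bigoplus_{i}\rr^{i}M$ is finitely generated over a polynomial ring over $\Lambda$. By the Artin--Rees argument, there is $\nu\geq1$ such that $pM\cap\rr^{i+\nu}M\subset p\rr^{i+1}M$ for all $i\geq0$. Let $\Lambda[y]$ be a polynomial ring with one variable for each of finitely many generators $\tau$ of $\rr^{\nu}$, and let this variable act on $M[1/p]$ by $\tau/p$. Generators $m_{1},\dots,m_{l}$ of $M$ define a map $\Lambda[y]^{l}\to M[1/p]$. Write $\mathbf{e}_{i}$ for the standard basis, $\cK$ for the kernel, and $\overline{\cK}$ for the image of $\cK$ in $\Omega[y]^{l}$. Extend $v_{s}$ and $v$ by giving the variables $y$ valuation zero.

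\emph{Step 1: setting $y=0$ maps $\overline{\cK}$ into the kernel of $\Omega^{l}\to M/\rr M$.} An element of $\cK$ gives a relation $\sum_{i=0}^{n}p^{-i}m^{(i)}=0$. Here $m^{(i)}\in\rr^{\nu i}M$, and $m^{(0)}$ is the image of the constant term. If $n>0$, then $m^{(n)}\in pM\cap\rr^{\nu n}M$. So $m^{(n)}/p$ lies in $\rr^{\nu(n-1)+1}M$ and can be absorbed in $m^{(n-1)}$. Descending on $n$, we find $m^{(0)}\in\rr M$.

\emph{Step 2: for large $s$, the $v_{s}$-symbols of the elements of $\cK$ lie in $(\gr\overline{\cK})[\pi]$.} The Rees ring of $\Omega$ is Noetherian \cite[Chapter II]{LvO}, hence so is that of $\Omega[y]$. We can therefore find finitely many $k_{i}\in\cK$, with $\overline{k}_{i}\neq0$, such that each $\overline{k}\in\overline{\cK}$ equals $\sum\overline{k}_{i}\overline{\lambda}_{i}$ with $v(\overline{k}_{i})+v(\overline{\lambda}_{i})\geq v(\overline{k})$. Take $s$ so large that $\sigma_{s}(k_{i})=\sigma(\overline{k}_{i})$. Let $k\in\cK$ satisfy $v_{s}(k)\geq d$. Lifting the $\overline{\lambda}_{i}$ without changing their valuations, we get $k=\sum k_{i}\lambda_{i}+pk'$, with $k'\in\cK$ and $v_{s}(k')\geq d-s$. By induction on $d$, the component of $k$ of degree $d$ lies in $(\gr\overline{\cK})[\pi]$.

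\emph{Step 3.} By \eqref{F Cauchy}, there is $c$, independent of $s$, such that all the $S_{n}$ lie in $p^{-c}\T[\rr^{\nu}/p]$. So $S_{n}m_{i}$ is the image of an element of $p^{-c}\Lambda[y]^{l}$. Choose a critical $s$ so large that Step 2 applies and $v_{s}(z)<-cs\leq0$; this is possible by Lemma \ref{L Casimir}. Choose $z'\in\Lambda[1/p]$ with $v_{s}(z-z')>0$. By Lemma \ref{L Sen}, for large $n$ the vector $m_{i}z'-S_{n}m_{i}$ has quotient norm less than one. The relations among the $m_{i}$ over $\Lambda[1/p]$ are dense in those over $\mathcal{D}_{s}$. So this vector is the image of an element of $\Lambda[1/p]^{l}$ of positive valuation.

It follows that $\cK[1/p]$ contains an element with symbol $\mathbf{e}_{i}\sigma_{s}(z)$. By Step 2 and Lemma \ref{L Casimir}, both $\mathbf{e}_{i}Q_{0}^{q}$ and $\mathbf{e}_{i}Q_{1}^{q}$ lie in $\gr\overline{\cK}$. These symbols do not involve $y$. By Step 1, $\gr(M/\rr M)$ is a quotient of $(\F_{p}[\xi]/(Q_{0}^{q},Q_{1}^{q}))^{l}$. This ring has dimension one, by Lemma \ref{L independent}.
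\end{proof}

\subsection{Two Hecke operators}

Apply Lemma \ref{L slopes} to the action of $\T$ on
\begin{equation*}
V:=\overline{M}\otimes_{\Omega}\cQ=\bigoplus\nolimits_{i}V_{i}.
\end{equation*}
Let $\qq_{i}$ be the prime ideal on which $w_{i}$ is infinite. Then $w_{i}$ defines a valuation on the field of fractions of $\T/\qq_{i}$. The lattice spanned by $\overline{M}$ is $\T$-stable. Together with \eqref{F nilpotent}, this shows that $w_{i}\geq0$ on $\T$ and $w_{i}\geq1/e_{0}$ on $\rr$.

\begin{lemma}\label{L residue}
The residue field of $w_{i}$ is transcendental over $\F_{p}$.
\end{lemma}

\begin{proof}
Suppose that it is algebraic. A non-zero residue is the class of a fraction $a/b$ with $a,b\in\T$, and we may arrange that $w_{i}(a)=w_{i}(b)\in\Z$. Choose a basis as in Lemma \ref{L slopes} $(2)$. If $f$ is the minimal polynomial of the residue, then $f(\sigma(a)\sigma(b)^{-1})$ is nilpotent by Lemma \ref{L slopes} $(3)$. Since $f$ stays irreducible over $\F_{p}(\xi)$, we get $\deg f\leq\dim V_{i}$. So the residue field is a finite field $\F$.

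If $\T/\qq_{i}$ is not finite, it embeds continuously in a power series ring $\F[[x]]$. The latter is finite over $\F_{p}[[t]]$ for any non-zero $t$ in the maximal ideal of $\T/\qq_{i}$. In either case $\dim\T/\qq_{i}\leq1$.

By \eqref{F nilpotent}, $\overline{M}/(\qq_{i}\overline{M}+\overline{M}I^{k})$ is a module over $\T/(\qq_{i}+\rr^{e_{0}k})$, a ring of length $O(k)$. By Proposition \ref{P fibre} it has $O(k)$ generators. So its dimension is $O(k^{2})$. On the other hand, $\qq_{i}$ acts nilpotently on $V_{i}$, so $V/\qq_{i}V\neq0$. Thus $\overline{M}/\qq_{i}\overline{M}$ has positive rank over $\Omega$, and the same dimension is $\gg k^{3}$. This is a contradiction.
\end{proof}

The next proposition is the key point. Its proof uses the fact that there are too few eigenforms for two Hecke operators and the Casimir operator to have independent symbols.

\begin{proposition}\label{P symbols}
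For every $i$ there are $a,b\in\T$, an integer $d>0$ and a basis of $V_{i}$ with the following properties. On $V_{i}$ we have $v(a)=v(b)=d$. For every joint eigenvalue $(\lambda,\mu)\in\overline{\F_{p}(\xi)}{}^{2}$ of the commuting matrices $\sigma(a)$ and $\sigma(b)$, both $Q_{0}$ and $Q_{1}$ are algebraic over $\F_{p}(\lambda,\mu)$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the operators.} By Lemma \ref{L residue} no $\qq_{j}$ contains $\rr$, so there is $t_{0}\in\rr$ outside all the $\qq_{j}$. If $x\in\T$ distinguishes two of the $w_{j}$, then for large $k$ so does $x+t_{0}^{k}$, and all the slopes of this element are finite. A suitable monomial $t$ in $t_{0}$ and finitely many such elements has slopes $w_{j}(t)$ which are distinct positive integers.

Choose $a,b\in\T$ such that $a/b$ has transcendental residue for $w_{i}$. After multiplying both by a power of $b$ and by $t$, we have $w_{i}(a)=w_{i}(b)=d\in\Z_{>0}$. By Lemma \ref{L slopes} $(2)$, choose bases of all the $V_{j}$ in which $v(t)=w_{j}(t)$, and such that $v(a)=v(b)=d$ on $V_{i}$. Let $\alpha$ and $\beta$ be the symbols of $a$ and $b$ on $V_{i}$.

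If $f$ is a non-zero binary form over $\F_{p}$, then $w_{i}(f(a,b))=d\deg f$. So $f(\alpha,\beta)$ is invertible, by Lemma \ref{L slopes} $(3)$. Considering the homogeneous part of least degree, we see that $\det f(\alpha,\beta)\neq0$ for every non-zero polynomial $f$. Hence the two entries of each joint eigenvalue $(\lambda,\mu)$ are algebraically independent over $\F_{p}$.

\emph{Step 2: lifting to characteristic zero.} The module $M\otimes_{\Lambda}\Lambda_{(p)}$ is free, and its reduction is dense in $V$. Choose a basis of it whose reduction is very close to our basis of $V$. Apply \eqref{F limit} to the entries of the matrices of $t$, $a$ and $b$. For a large critical $s$, we obtain a basis of $M\otimes_{\Lambda}\cQ_{s}$ in which:
\begin{itemize}
\item the diagonal blocks of $t$ have valuations $w_{j}(t)$ and invertible symbols;
\item the other blocks of $t$ have valuation at least $c$, where $c$ is as large as we wish;
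\item the $i$-th diagonal blocks of $a$ and $b$ have valuation $d$ and symbols $\alpha$ and $\beta$;
\item $v_{s}(a)$ and $v_{s}(b)$ are bounded below independently of $c$.
\end{itemize}
For large $c$, the conjugation provided by Lemma \ref{L Hensel} does not change the symbols of these blocks of $a$ and $b$. So $M\otimes_{\Lambda}\cQ_{s}$ has a $\T$-stable summand $V'$, with a basis in which $a$ and $b$ have symbols $\alpha$ and $\beta$. We now fix $s$. The central element $z$ of $\cQ_{s}$ acts on $V'$ by a scalar matrix.

\emph{Step 3: an auxiliary polynomial.} The space $\bigoplus_{k\leq K}M\otimes_{\Lambda}W_{k}$ has dimension $O(K^{2})$. By (H2), the commuting operators $a$, $b$ and $z$ act semisimply on it, so they generate an algebra of dimension $O(K^{2})$. Hence there is a polynomial $F$ in three variables over $\Z_{p}$, not divisible by $p$ and of degree $R=O(K^{2/3})$, such that $F(a,b,z)$ kills this space.

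For $x\in M$, the coordinates of $F(a,b,z)x\in P\otimes_{\Lambda}\mathcal{D}$ kill $\cP_{K}$. For every $s'$, their norms $\|\cdot\|_{s'}$ are at most $\max(1,\|z\|_{s'})^{R}$. Let $x$ run through a fixed set of generators of $M$. Lemma \ref{L Schwarz} then gives
\begin{equation}\label{F small}
v_{s}\big(F(a,b,z)|_{V'}\big)\geq s\delta K-O(R).
\end{equation}

Suppose that $\sigma_{s}(z)$ is transcendental over $\F_{p}(\pi,\lambda,\mu)$. Give $p$ the weight $s$, and give the three variables the weights $d$, $d$ and $v_{s}(z)$. Let $\omega$ be the least weight of a term of $F$. Since $p\nmid F$, we have $\omega\leq O(R)$. The terms of weight $\omega$ define a non-zero polynomial $F_{0}$ over $\F_{p}[\pi]$. The component of degree $\omega$ of $F(a,b,z)|_{V'}$ is $F_{0}(\alpha,\beta,\sigma_{s}(z))$, which has the non-zero eigenvalue $F_{0}(\lambda,\mu,\sigma_{s}(z))$. So the left hand side of \eqref{F small} equals $\omega$. This is impossible for large $K$.

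Therefore $Q_{0}^{q}\pi^{2}+Q_{1}^{q}\pi+Q_{0}^{pq}$ is algebraic over $\F_{p}(\lambda,\mu)(\pi)$. As $\pi$ is transcendental over $\overline{\F_{p}(\xi)}$, we may specialize it to three elements of $\overline{\F}_{p}$ at which the algebraic relation stays non-trivial. It follows that $Q_{0}$ and $Q_{1}$ are algebraic over $\F_{p}(\lambda,\mu)$.
\end{proof}

\section{Proof of the non-vanishing theorem}

\subsection{Linear independence of Hecke translates}

Let $(M,\T)$ be a Hecke module.

\begin{proposition}\label{P translates}
Let $\theta\in\N(M)$ be not divisible by $p$. There are six elements of $\T^{\otimes3}$ and a constant $c>0$ with the following property. Whenever $R\geq1$ and $p^{n}\geq cR$, the translates of $\theta$ by the $\binom{R+6}{6}$ monomials of degree at most $R$ in these elements are linearly independent in $\N_{n}(P)/p$.
\end{proposition}

\begin{proof}
The ring $\Omega_{3}:=\F_{p}[[G^{3}]]$ has graded ring $\F_{p}[\xi^{(1)},\xi^{(2)},\xi^{(3)}]$. Give $\F_{p}[[G^{3}/G]]$ the quotient filtration. Using an ordered basis of $G^{3}$ which ends with a basis of the diagonal, we see that its graded module is $\gr\Omega_{3}/\mathfrak{h}$. Here $\mathfrak{h}$ is the prime ideal defining $\xi^{(1)}+\xi^{(2)}+\xi^{(3)}=0$.

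Let $\Sigma$ be the set of homogeneous elements outside $\mathfrak{h}$, and let $\mathcal{R}$ be the microlocalization of $\Omega_{3}$ at $\Sigma$ (see \cite{AVV} or \cite[Chapter IV]{LvO}). It is a complete filtered ring, in which the elements with symbol in $\Sigma$ are invertible. It satisfies $\gr(\mathcal{R}\otimes A)=\Sigma^{-1}\gr A$ for every finitely generated $\Omega_{3}$-module $A$ with a good filtration. Put
\begin{equation*}
\mathcal{N}:=\mathcal{R}\otimes_{\Omega_{3}}\F_{p}[[G^{3}/G]].
\end{equation*}
Since $\gr\Omega_{3}/\mathfrak{h}$ is a domain, the map $\F_{p}[[G^{3}/G]]\to\mathcal{N}$ preserves the order function $v$. A non-zero polynomial in a single $\xi^{(i)}$ does not lie in $\mathfrak{h}$. So the three maps $\Omega\to\mathcal{R}$ extend to filtered maps $\cQ\to\mathcal{R}$, with commuting images. Our bases of the $V_{i}$ now identify
\begin{equation*}
\mathcal{N}(M):=\overline{M}^{\widehat{\otimes}3}\otimes_{\Omega_{3}}\mathcal{N}=V^{\otimes3}\otimes_{\cQ^{\otimes3}}\mathcal{N}
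\end{equation*}
with a sum of copies of $\mathcal{N}$. It decomposes into $\T^{\otimes3}$-stable summands, indexed by the triples $(V_{i_{1}},V_{i_{2}},V_{i_{3}})$.

The natural map $\mathcal{N}(M)\to\mathcal{N}(P)$ is given by a matrix over $\mathcal{R}$. So for $y\in\N(M)/p$, the order of its image in $\N(P)/p$ is at least its order in $\mathcal{N}(M)$, up to a constant. We need the opposite inequality. By (H1), the map $V\to\overline{P}\otimes_{\Omega}\cQ$ is injective, so it has a $\cQ$-linear left inverse. This gives a left inverse of $\mathcal{N}(M)\to\mathcal{N}(P)$, again a matrix over $\mathcal{R}$. Hence
\begin{equation}\label{F compare}
v(y\text{ in }\N(P)/p)\leq v(y\text{ in }\mathcal{N}(M))+O(1).
\end{equation}
By Lemma \ref{L injective}, $\theta$ is non-zero in $\mathcal{N}(P)$, hence in $\mathcal{N}(M)$. Choose a summand in which it has a non-zero component $\theta'$. For $j=1,2,3$, let $a_{j},b_{j}$ be the operators attached to $V_{i_{j}}$ by Proposition \ref{P symbols}, acting on the $j$-th factor, and let $d_{j}$ be their valuation.

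Let $F\neq0$ be a polynomial over $\F_{p}$ in six variables, of degree at most $R$. Give the variables $a_{j},b_{j}$ the weight $d_{j}$, and let $F_{0}$ be the part of $F$ of least weight $\omega$. Then $\omega\leq R\max d_{j}$. On our summand, the component of degree $\omega$ of $F(a_{1},b_{1},\dots,a_{3},b_{3})$ acts on the graded module by a matrix over the field of fractions of $\gr\Omega_{3}/\mathfrak{h}$. The eigenvalues of this matrix are the elements
\begin{equation*}
F_{0}(\lambda_{1},\mu_{1},\lambda_{2},\mu_{2},\lambda_{3},\mu_{3}),
\end{equation*}
where $(\lambda_{j},\mu_{j})$ is a joint eigenvalue of $\sigma(a_{j})$ and $\sigma(b_{j})$. By Proposition \ref{P symbols}, the six functions of Lemma \ref{L independent} are algebraic over $\F_{p}(\lambda_{1},\dots,\mu_{3})$. So $\lambda_{1},\dots,\mu_{3}$ are algebraically independent, and the matrix is invertible. It follows that
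\begin{equation*}
v\big(F(a_{1},\dots,b_{3})\theta'\big)=\omega+v(\theta').
\end{equation*}
By \eqref{F compare}, the image of $F(a_{1},\dots,b_{3})\theta$ in $\N(P)/p$ has order $O(R)$, uniformly in $F$. But $G_{n}=G^{p^{n-3}}$, so every element of the kernel of $\N(P)/p\to\N_{n}(P)/p$ has order at least $p^{n-3}$. The proposition follows.
\end{proof}

\begin{corollary}\label{C count}
Let $\theta\in\N(M)$.
\begin{itemize}
\item[$(1)$] If $\theta\neq0$, its image in $\N_{n}(M)\otimes\overline{\Q}_{p}$ has $\gg p^{6n}$ non-zero eigencomponents, for all large $n$.
\item[$(2)$] If $\Nm\theta\neq0$, the vectors $\spe_{\uk}(\theta)$ with $k_{i}\leq K$ have $\gg K^{6}$ non-zero eigencomponents in total, for all large $K$.
\end{itemize}
\end{corollary}

\begin{proof}
By (H2), the span of the Hecke translates of a vector is contained in the span of its eigencomponents. It is therefore enough to find many independent translates.

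For $(1)$, write $\theta=p^{e}\theta_{0}$ with $\theta_{0}$ not divisible by $p$. Apply Proposition \ref{P translates} to $\theta_{0}$, with $R=\lfloor p^{n}/c\rfloor$. Since $\N_{n}(P)$ is free over $\Z_{p}$, the translates are independent in $\N_{n}(P)[1/p]$, and hence in $\N_{n}(M)[1/p]$.

For $(2)$, write $\Nm\theta=p^{e}\theta_{0}$ in the same way. Let $n$ be maximal with $32p^{n+e}\leq K$, and take $R$ as before, so that $R\gg K$. Let $F$ be a $\Z_{p}$-linear combination of the monomials attached to $\theta_{0}$, with some coefficient a unit. Suppose that $\spe_{\uk}(F\theta)=0$ whenever $k_{i}\leq K$. By Lemma \ref{L weights}, $p^{e}F\theta_{0}$ is divisible by $p^{e+1}$ in $\N_{n}(P)$. This contradicts Proposition \ref{P translates}.
\end{proof}

\subsection{Diagonal cycles and central values}

We can now combine Corollary \ref{C count} with the vectors constructed in Proposition \ref{P theta} and in \S\ref{SS period}.

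\begin{theorem}\label{T Main}
Let $p$ be a prime. The following hold for all large $m$ and $K$, with implied constants depending only on $p$ and $D$.
\begin{itemize}
\item[$(1)$] Let $g$ be the genus of $X=X_{0}(p^{m})$. For $\gg g^{3}$ triples $\f\in\mathcal{F}(p^{m})^{3}$, there is a twisted diagonal cycle $Z$ on $X^{3}$ such that $\AJ(\varepsilon Z)$ has a non-zero $\f$-component.
\item[$(2)$] The homologically trivial $1$-cycles on $X^{3}$ defined over $\Q$ generate a subgroup of rank $\gg g^{3}$ in $\Griff(X^{3})$. The $\Q_{p}$-span of their Abel--Jacobi images has dimension $\asymp g^{3}$.
\item[$(3)$] We have $\kappa(\f)\neq0$ for $\gg K^{6}$ balanced triples of cuspidal eigenforms of level one and weights at most $K$.
\item[$(4)$] Let $D$ be a product of an odd number of distinct primes, with $p\nmid D$. Then $L(\f,1/2)\neq0$ for $\gg K^{6}$ balanced triples of newforms of level $D$ and weights at most $K$, and for $\gg p^{3m}$ triples in $\mathcal{F}(Dp^{m})^{3}$.
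\end{itemize}
\end{theorem}

\begin{proof}
Put $n=\lfloor m/2\rfloor$, so that $g\asymp p^{m}\asymp p^{2n}$. For the first three parts, let $\theta$ be as in Proposition \ref{P theta}.

$(1)$ By Corollary \ref{C count} $(1)$, the class $\kappa_{n}$ has $\gg p^{6n}$ non-zero eigencomponents. So does its pull-back, the class of the diagonal of $Y_{n}^{3}$. The cuspidal eigensystems in $H^{1}(\overline{Y}_{n})$ come from $\mathcal{F}(p^{2n})$, which has $O(p^{2n})$ elements. The Eisenstein ones come from Dirichlet characters modulo $p^{n}$. Hence only $O(p^{5n})$ triples have an Eisenstein entry.

Let $\f$ be one of the remaining triples with a non-zero component, and let $\pi_{i}$ be the local component of $f_{i}$ at $p$. It is irreducible and has a non-zero vector fixed by the subgroup $K_{0}(p^{m})\subset\wG$ which defines $Y_{0}(p^{m})$. Consider the maps from $\pi_{i}^{G_{n}}$ to $\pi_{i}^{K_{0}(p^{m})}$ obtained by translating by some $\gamma\in\PGL_{2}(\Q_{p})$ and then averaging. By irreducibility they have trivial common kernel, and so do their triple tensor products. Up to non-zero scalars, these maps are induced by the correspondences of \S\ref{SS cycles}. So some twisted diagonal cycle has a class with non-zero $\f$-component.

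$(2)$ Discard the triples in which some form has complex multiplication, or two forms are twists of each other. The imaginary quadratic fields and the quadratic twisting characters which can occur are unramified outside $p$, so they are finite in number. For each field there are $O(p^{m/2})$ Hecke characters giving a form in $\mathcal{F}(p^{m})$, because their restriction to $\Z_{p}^{\times}$ is prescribed. We have thus discarded $O(p^{5m/2})$ triples, and $(1)$ leaves a set $\mathcal{S}$ of $\gg g^{3}$ triples.

Let $\f\in\mathcal{S}$. By \cite{Ri}, the Zariski closure of the Galois image of each $f_{i}$ contains $\mathrm{SL}_{2}$. Two of the adjoint representations cannot become isomorphic on an open subgroup, for then the two forms would be twists. By Goursat's lemma, the Zariski closure of the joint image contains $\mathrm{SL}_{2}^{3}$. So $V_{\f}$ is irreducible on every open subgroup, and it has four distinct Hodge--Tate weights. The $\f$-part $H_{\f}$ of $H^{1}(\overline{X},\overline{\Q}_{p})^{\otimes3}(2)$ is a sum of copies of $V_{\f}$.

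Let $\mathcal{Z}$ be the group of homologically trivial $1$-cycles defined over $\Q$, and consider
\begin{equation*}
\AJ_{\mathcal{S}}:\mathcal{Z}\to\bigoplus\nolimits_{\f\in\mathcal{S}}H^{1}(\Q,H_{\f}).
\end{equation*}
The span of the image is Hecke stable and has a non-zero projection to every summand. So its dimension is at least $\#\mathcal{S}$. Now let $Z\in\mathcal{Z}$ be algebraically trivial over $\overline{\Q}$. Over some number field $E$, it is the image of a degree zero divisor on a smooth projective curve $\mathcal{C}$ under a correspondence. The restriction of its class to $E$ then comes from $H^{1}(E,H^{1}(\overline{\mathcal{C}},\overline{\Q}_{p})(1))$. Since $H^{1}(\overline{\mathcal{C}})$ has only two Hodge--Tate weights, it has no non-zero map to $H_{\f}$ which is equivariant over $E$. Restriction to $E$ is injective on $H^{1}(\Q,H_{\f})$, so $\AJ_{\mathcal{S}}(Z)=0$. Thus $\AJ_{\mathcal{S}}$ factors through the image of $\mathcal{Z}$ in $\Griff(X^{3})$, and both lower bounds follow.

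For the upper bound, $H^{3}(\overline{X}^{3},\Q_{p}(2))$ has dimension $O(g^{3})$, and the Abel--Jacobi classes are unramified outside $p$. As $\T$ has finitely many maximal ideals, the residual constituents of this representation belong to a finite set independent of $m$. Each of them has finite $H^{1}$ over $\Z[1/p]$. The bound $O(g^{3})$ follows by d\'{e}vissage.

$(3)$ Apply Corollary \ref{C count} $(2)$. In level one there is at most one Eisenstein eigensystem in each weight, so only $O(K^{5})$ triples are not cuspidal.

$(4)$ Apply both parts of Corollary \ref{C count} to the vector $\theta$ of \S\ref{SS period}. Only finitely many eigensystems come from one-dimensional representations. The others correspond to newforms of level $D$ and weight $2k+2$ in the one case, and to elements of $\mathcal{F}(Dp^{2n})$ in the other.
\end{proof}

There are $O(K^{2})$ newforms of a fixed level and weight at most $K$, and $O(p^{m})$ forms in $\mathcal{F}(p^{m})$ or $\mathcal{F}(Dp^{m})$. So the theorem gives the statements $(A)$, $(B)$ and $(C)$ of the introduction. The lower bound for the Griffiths group also holds for $X_{0}(Np^{m})$ with any fixed $N$: pull-back along $X_{0}(Np^{m})^{3}\to X_{0}(p^{m})^{3}$ is injective up to torsion, and the ratio of the genera is bounded.

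\end{document}
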